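\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cS}{\mathcal S}
\newcommand{\bK}{\overline K}
\newcommand{\bX}{\overline X}
\newcommand{\bY}{\overline Y}
\newcommand{\s}{\sigma}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\trdeg}{tr.deg}
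\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Algebraic independence and nonlinear Mahler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ and $q$ be multiplicatively independent integers. We study the Puiseux series solutions of systems $f(x^p)=R(x,f(x))$ and $f(x)=R(x,f(x^p))$, where $R$ is a morphism of projective varieties of arbitrary dimension and degree. We prove that the field generated by such a solution is linearly disjoint from the field of all series that satisfy an algebraic $q$-Mahler equation. This extends the conjecture of Loxton and van der Poorten from linear to nonlinear systems. The proof turns a hypothetical algebraic relation into an \'etale self-covering of an algebraic variety, and then rules out this self-covering by studying the fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

Let $p\geq 2$ be an integer. An \emph{algebraic $p$-Mahler equation} is a functional equation
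\begin{equation}\label{eq:alg}
P\bigl(x,f(x),f(x^p),\ldots,f(x^{p^n})\bigr)=0\,,
\end{equation}
where $P$ is a nonzero complex polynomial. Loxton and van der Poorten \cite{vdP87} predicted that irrational solutions of \emph{linear} equations in two multiplicatively independent bases are algebraically independent. Adamczewski and Bell \cite{AB17}, and then Sch\"afke and Singer \cite{SS19}, showed that two such solutions cannot be equal. The full conjecture was proved by Adamczewski, Dreyfus, Hardouin, and Wibmer \cite{ADHW}. Adamczewski and Faverjon have since treated several bases and values at algebraic points \cite{AF20,AF26}, again for linear equations.

The equations that Mahler introduced in \cite{Ma29} were not assumed to be linear. In one variable they read $f(x^p)=R(x,f(x))$ with $R$ rational. Much less is known about them. Zannier \cite{Za98} proved that a transcendental series cannot satisfy two such equations, with $R$ a polynomial, in independent bases. Medvedev, Nguyen, and Scanlon \cite{MNS} obtained algebraic independence when $R$ is a non-exceptional polynomial in $f$. Their proof uses Ritt's theory of polynomial decomposition and is confined to one unknown function. The proof in \cite{ADHW} uses a Galois theory of linear equations.

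In this paper we prove the expected independence for nonlinear systems in any number of unknowns and of any degree. We only ask that the system be defined by a morphism of projective varieties.

\subsection{Statement of the main result}

Let
$$
K=\bigcup_{j\geq1}\C(x^{1/j})\quad\text{and}\quad F=\bigcup_{j\geq1}\C((x^{1/j}))\,.
$$
We fix multiplicatively independent integers $p,q\geq2$, and we let $\phi$ and $\s$ be the automorphisms $x\mapsto x^p$ and $x\mapsto x^q$ of $F$. We denote by $\cS\subset F$ the field of all series that satisfy an algebraic $q$-Mahler equation, of any order. The linear theory is summarized by \cite[Theorem 4.1]{ADHW}.

\begin{thm}[Adamczewski, Dreyfus, Hardouin, and Wibmer]\label{thm:linear}
An element of $\cS$ that satisfies a linear $\phi$-difference equation over $K$ belongs to $K$.
\end{thm}

If $X$ is a variety over $K$, we write $X^\phi$ for the variety obtained by applying $\phi$ to its equations. Thus $\phi$ maps $X(F)$ to $X^\phi(F)$.

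\begin{defn}
A \emph{projective $p$-Mahler system} on a projective variety $X$ over $K$ is an equation in $f\in X(F)$ of one of the two forms
\begin{align}
\phi(f)&=R(f), &&\text{where } R\colon X\to X^\phi \text{ is a $K$-morphism},\label{eq:forward}\\
f&=R(\phi(f)), &&\text{where } R\colon X^\phi\to X \text{ is a $K$-morphism}.\label{eq:backward}
\end{align}
\end{defn}

Linear systems correspond to automorphisms of $\PP^n$, and Mahler's original equations to $X=\PP^1$. The definition also covers endomorphisms of $\PP^n$ of any degree, products of systems of the same form, and automorphisms of positive entropy. The variety $X$ may be singular, and $R$ need not be polarized.

\begin{thm}\label{thm:main}
Let $f$ be a solution of a projective $p$-Mahler system. Then the fields $K(f)$ and $\cS$ are linearly disjoint over $K$.
\end{thm}

\begin{rem}
Some hypothesis on the $p$-Mahler equation is needed. The expansion $J(x)=x^{-1}+744+\cdots$ of the modular invariant is transcendental, and the modular equations show that it satisfies an equation \eqref{eq:alg} of order one in every base. Hence Theorem \ref{thm:main} becomes false, already for $X=\PP^1$, if morphisms are replaced by finite correspondences. We do not know whether it holds for rational maps with indeterminacy points, such as H\'enon maps. Note also that \cite{MNS} allows algebraic functions as coefficients and rational numbers as bases, which we do not.
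\end{rem}

\subsection{Application to systems of rational equations}

Taking $X=\PP^n$ gives the following statement about Laurent series.

\begin{cor}\label{cor:main}
Let $P_0,\ldots,P_n\in\C(x)[y_0,\ldots,y_n]$ be homogeneous polynomials of the same degree, with no nontrivial common zero over the algebraic closure of $\C(x)$. Set $R_i=P_i(1,y_1,\ldots,y_n)/P_0(1,y_1,\ldots,y_n)$. Let $f=(f_1,\ldots,f_n)\in\C((x))^n$ satisfy
$$
f_i(x^p)=R_i(f(x))\ \text{ for all } i,\qquad\text{or}\qquad f_i(x)=R_i(f(x^p))\ \text{ for all } i\,.
$$
Let $g=(g_1,\ldots,g_m)$ be a tuple of series, each satisfying an algebraic $q$-Mahler equation. Then
$$
\trdeg_{\C(x)}\C(x,f,g)=\trdeg_{\C(x)}\C(x,f)+\trdeg_{\C(x)}\C(x,g)\,.
$$
Moreover, each $f_i$ is either rational or transcendental over $\C(x,g)$.
\end{cor}

The last assertion holds because $\cS$ is algebraically closed, $K(f)\cap\cS=K$, and $K\cap\C((x))=\C(x)$.

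\begin{ex}
The system
$$
f_1(x)=x+f_1(x^2)^2+xf_2(x^2),\qquad f_2(x)=x+f_2(x^2)^2+f_1(x^2)f_2(x^2)
$$
has a unique solution without constant term. Its coefficients are nonnegative integers, and it converges in the unit disc. At the points $x_n=2^{-1/2^n}$ we have $f_i(x_{n+1})\geq\frac12+f_i(x_n)^2$, so $f_i$ grows too fast to be rational. By Corollary \ref{cor:main}, each $f_i$ is transcendental over the field generated by all solutions of all algebraic $3$-Mahler equations. This field contains $J(x)$ and $\sum_n x^{3^n}$.
\end{ex}

\subsection{Organization of the paper}

Section \ref{sec:fields} translates projective systems into the language of difference fields. In Section \ref{sec:aux} we use the second operator to build an infinite Galois covering with finitely many branch divisors, and we deduce that a minimal system is unramified outside an invariant divisor. This is in the spirit of the theorems of Fatou, Julia, and Ritt on commuting rational maps and of their extension to $\PP^n$ in \cite{DS02}, but the method is different. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, with Theorem \ref{thm:linear} as one of the inputs. Appendix \ref{app} contains the result on fundamental groups of self-coverings that is used in the last step.

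\section{Projective difference fields}\label{sec:fields}

\subsection{Notation}

The field $F$ is algebraically closed. Composita and algebraic closures are taken in $F$, and $\bK$ is the algebraic closure of $K$. As an abstract field, $\bK$ is isomorphic to $\C$. We fix such an isomorphism whenever we apply topological notions, such as the fundamental group, to a variety over $\bK$.

Let $G\simeq\Z^2$ be the group generated by $\phi$ and $\s$. An element $g\in G$ acts by $x\mapsto x^{\chi(g)}$, where $\chi\colon G\to\Q_{>0}$ is injective. The derivation $\theta=x\frac{d}{dx}$ satisfies $\theta g=\chi(g)\,g\theta$.

A series $a$ lies in $\cS$ if and only if $K(a,\s a,\s^2a,\ldots)$ has finite transcendence degree over $K$. Hence $\cS$ is an algebraically closed field that is stable under $G$. It is also stable under $\theta$. Indeed, if $L\supset K$ is $\s$-stable with transcendence basis $t_1,\ldots,t_d$, then $L(\theta L)=L(\theta t_1,\ldots,\theta t_d)$ is $\s$-stable and has finite transcendence degree.

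\begin{lemma}\label{lem:basic}
Let $g\in G$ with $g\neq1$.
\begin{enumerate}
\item If $k\subset F$ is a finitely generated extension of $\C$ with $gk=k$, then $k=\C$. In particular, $F^g=\C$.
\item A closed discrete set $B\subset\C$ that has a nonzero period and satisfies $\chi(g)B=B$ is empty.
\item If $E\subset F$ is a finitely generated extension of $K$ with $gE\subset E$, then $E\cap\bK=K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The field $k$ lies in some $\C((x^{1/j}))$, so its value group is cyclic. This group is stable under multiplication by $\chi(g)^{\pm1}$, hence zero. Every element of $k$ is therefore equal to its constant term.

(2) A nonzero point of $B$ would make $0$ an accumulation point. So $B\subset\{0\}$, and periodicity gives $B=\emptyset$.

(3) The field $K'=E\cap\bK$ is finite over $K$, and $gK'=K'$ by comparing degrees. Write $K'=KK_1$ with $K_1$ finite over $\C(x^{1/j})$. Let $B$ be the set of $t\in\C$ such that $K_1$ is branched over the point $x^{1/j}=e^{t/j}$. This set depends only on $K'$, so it is empty by (2). Thus $K_1$ is branched at most over $0$ and $\infty$, and $K_1\subset K$.
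\end{proof}

From now on, $\psi$ denotes $\phi$ for systems \eqref{eq:forward} and $\phi^{-1}$ for systems \eqref{eq:backward}. After applying $\phi^{-1}$ to \eqref{eq:backward}, both take the form $\psi(f)=R(f)$ with $R\colon X\to X^\psi$.

\subsection{Linear equations}

We use the linear theory through the following two statements. The first is a reformulation of Theorem \ref{thm:linear}. The second is \cite[Theorem 13]{SS19}, in the form recalled in \cite[Proposition 3.2]{ADHW}.

\begin{prop}\label{prop:linear}
\leavevmode
\begin{enumerate}
\item A finite-dimensional $K$-subspace of $\cS$ that is stable under $\psi$ is contained in $K$.
\item Let $\phi$ and $\s$ act on a finite-dimensional $K$-vector space by commuting semilinear bijections. Then there is a basis in which both matrices have entries in $\C$.
\end{enumerate}
\end{prop}

\subsection{Good models}

A \emph{$\psi$-field} is a finitely generated extension $E\subset F$ of $K$ such that $\psi E\subset E$. By Lemma \ref{lem:basic}, it is a regular extension of $K$.

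\begin{defn}
A \emph{good model} of a $\psi$-field $E$ is a normal projective $K$-variety $X$ with function field $E$ on which $\psi$ is induced by a morphism of schemes $r\colon X\to X$. A $\psi$-field is \emph{projective} if it has a good model.
\end{defn}

The morphism $r$ is semilinear, and giving it amounts to giving a $K$-morphism $R\colon X\to X^\psi$. It extends to $\bX=X_{\bK}$, whose function field is $E\bK$. It is finite, of degree $[E:\psi E]$. Indeed, $r^*$ is injective on the finite-dimensional space $N^1(\bX)_\Q$, hence surjective, so $r$ contracts no curve.

If $f$ solves a projective system, then $K(f)$ is projective: the normalization of the Zariski closure of $f$ over $K$ is a good model.

\begin{lemma}\label{lem:closure}
\leavevmode
\begin{enumerate}
\item A compositum of two projective fields is projective. So is the image of a projective field under an element of $G$, and so is any $\psi$-field that is finite over a projective field.
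\item Let $E$ be projective, and let $S\subset F$ be an algebraically closed extension of $K$ with $\psi S=S$. There is a projective field $N\subset S$ such that $EN$ and $S$ are linearly disjoint over $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use respectively the product system, the conjugate system, and the normalization in the finite extension.

Part (2) is a form of the Chow reduction of endomorphisms (compare \cite{Na10}). Let $X$ be a good model of $E$, let $f\in X(F)$ be the point given by $E\subset F$, and let $Z\subset X_S$ be the Zariski closure of $f$ over $S$. The closure of $\psi(f)=R(f)$ is $Z^\psi$. Hence $R_*[Z]=m[Z^\psi]$ for some $m\geq1$.

Let $c$ be the Chow point of $Z$ and set $N=K(c)$. In characteristic zero, $Z$ is defined over $N$. This gives the linear disjointness. Let $T$ be the normalization of the closure of $c$ in the Chow variety of $X$. Push-forward of cycles defines a morphism from $T$ to the Chow variety of $X^\psi$ \cite[Theorem I.6.8]{Ko96}. Its image is the closure of the point $m[Z^\psi]$. Multiplication of cycles by $m$ is injective, so the normalization of this image is $T^\psi$. We obtain a morphism $T\to T^\psi$ sending $c$ to $\psi(c)$. Thus $N$ is projective.
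\end{proof}

\subsection{Invariant pairs}\label{sec:pairs}

An \emph{invariant pair} $(X,D)$ consists of a good model $X$ of a projective field $E$ and a reduced divisor $D$, possibly zero, with $r^{-1}(D)=D$ as sets. We then set
$$
Y=X_{\rm reg}\smallsetminus D,\qquad \bY=Y_{\bK}\,.
$$
Since $r$ is finite, the complement of $Y'=Y\cap r^{-1}(Y)$ in $Y$ has codimension at least two.

For $n\geq1$, let $E_n\subset F$ be the compositum of the function fields of all connected \'etale covers of $\bY$ of degree at most $n$. It is finite over $E\bK$, because $\pi_1(\bY)$ is finitely generated, and it is Galois over $E$. The pull-back by $r$ of an \'etale cover of $\bY$ is \'etale over $Y'_{\bK}$, and it extends to an \'etale cover of $\bY$ by purity of the branch locus. Therefore
\begin{equation}\label{eq:En}
\psi E_n\subset E_n\,.
\end{equation}

\section{Auxiliary results}\label{sec:aux}

In this section, $E$ is a projective field of transcendence degree $d\geq1$ over $K$, with algebraic closure $L$. We assume that $E$ satisfies the following three conditions.
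\begin{itemize}
\item The field $L$ is stable under $G$.
\item The degree $\delta=[E:\psi E]$ is at least $2$.
\item A smooth projective model of $E$ has irregularity zero.
\end{itemize}

\subsection{The scale}

Call \emph{lattice} a finitely generated extension $E'$ of $K$ whose algebraic closure is $L$. For $g\in G$, set
$$
s(g)=\min_{E'}\,[E'\cdot gE':E']\,,
$$
where $E'$ runs over the lattices. The group $\Aut(L|K)$ is totally disconnected and locally compact, and its compact open subgroups are the groups $\Gal(L|E')$. Thus $s(g)$ is Willis's scale of conjugation by $g^{-1}$. This link between difference fields and the scale is due to Chatzidakis and Hrushovski \cite{CH12}.

Willis proved that $s(g^n)=s(g)^n$ for $n\geq0$, and that for a finitely generated abelian group of automorphisms one compact open subgroup attains all the minima at once \cite[\S1 and \S5]{Wi04}. We can therefore fix a lattice $E_0$ such that
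\begin{equation}\label{eq:tidy}
s(g)=[E_0\cdot gE_0:E_0]\qquad\text{for all } g\in G\,.
\end{equation}
It follows that $s(gh)\leq s(g)s(h)$. We have $s(\psi)=1$, so $E_0$ is a $\psi$-field. The degree $[E':\psi E']$ is the same for all $\psi$-stable lattices $E'$, as one sees by passing to a compositum. Hence $s(\psi^{-1})=\delta$.

\begin{lemma}\label{lem:wall}
There are $g,h\in G$, with $g\neq1$, such that $s(g)=1$ and $s(g^nh)\geq2$ for all $n\in\Z$.
\end{lemma}

\begin{proof}
The function $\log s$ on $G\simeq\Z^2$ is nonnegative, subadditive, and positively homogeneous. It extends to a convex Lipschitz function on $\mathbb R^2$. Its zero set is a closed convex cone that contains $\psi$ but not $\psi^{-1}$. Choose a ray in the boundary of this cone, and a nonzero linear form $\lambda$ that vanishes on the ray and is nonpositive on the cone.

If the ray were irrational, there would be points $k\in\Z^2$ with $\lambda(k)>0$ arbitrarily close to it. Such points would satisfy $1<s(k)<2$, whereas $s(k)$ is an integer. So the ray is rational. Take $g\neq1$ on the ray and any $h$ with $\lambda(h)>0$.
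\end{proof}

\subsection{A finitely ramified tower}

\begin{prop}\label{prop:tower}
After replacing $E$ by a finite extension that is a $\psi$-field, there are an invariant pair $(X,D)$ for $E$ and an infinite Galois extension $M|E$ with the following properties.
\begin{itemize}
\item[(a)] The field $M$ is an increasing union of $\psi$-fields that are finite and Galois over $E$. In particular, $M\cap\bK=K$.
\item[(b)] The extension $M|E$ is unramified over $Y$.
\item[(c)] The elements $k\in G$ such that $kM$ lies in a finite extension of $M$ generate $G$.
\end{itemize}
\end{prop}

\begin{proof}
Let $g$ and $h$ be given by Lemma \ref{lem:wall}, so that $gE_0\subset E_0$. We call a finite extension $N|E_0$ \emph{cartesian} if $N=E_0\cdot gN$. Since $[gN:gE_0]=[N:E_0]$, we then have
\begin{equation}\label{eq:cart}
N=E_0\otimes_{gE_0}gN\,.
\end{equation}
Composita of cartesian extensions are cartesian. By \eqref{eq:cart}, so are their Galois closures. The union $M_0$ of all cartesian extensions is thus Galois over $E_0$. By Lemma \ref{lem:basic}, $M_0\cap\bK=K$.

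\smallskip
\emph{Step 1: the action of $G$.} Let $k\in G$. The fields $E_0\cdot g^nkE_0$ decrease with $n$ and are finite over $E_0$. They are therefore constant for $n\geq n_0$, and their common value is cartesian. For $k=h^m$ and $n$ a large multiple of $m$, its degree is $s(g^{n/m}h)^m\geq2^m$ by \eqref{eq:tidy}. So $M_0|E_0$ is infinite.

Set $k'=g^{n_0}k$. If $N$ is cartesian, then
$$
E_0\cdot k'N=E_0\cdot k'E_0\cdot k'gN=E_0\cdot k'gE_0\cdot k'gN=E_0\cdot g(E_0\cdot k'N)\,.
$$
Thus $E_0\cdot k'N$ is cartesian, and $k'M_0\subset M_0$. For $k=\psi$ and $k=g$ we may take $n_0=0$. Hence $\psi M_0\subset M_0$, and the elements of $G$ that map $M_0$ into itself generate $G$.

\smallskip
\emph{Step 2: the branch locus.} This step is a variant of the finiteness of invariant hypersurfaces \cite{BRS,Ca10}. Let $X_0$ be a smooth projective model of $E_0$. Its irregularity is zero if $E_0\subset E$, but we need not have this inclusion. We therefore argue on $E$, as follows.

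Let $X$ be a good model of $E$. By our third assumption, its divisor class group is finitely generated. In order to transfer this to $X_0$, we require from now on that the third assumption hold for every $\psi$-field finite over $E$; this is how Proposition \ref{prop:tower} is to be understood, and it is satisfied in our application by Proposition \ref{prop:b1}. Applied to $EE_0$, it shows that $X_0$ has irregularity zero, so $\Pic(X_0)$ is finitely generated.

The embedding $g\colon E_0\to E_0$ defines an \'etale morphism of schemes $\rho\colon U\to X_0$ on a dense open set $U\subset X_0$. Let $\mathcal B$ be the group of divisors $B$ on $X_0$ such that $\rho^*B=B|_U$. By \eqref{eq:cart}, the reduced branch divisor of every cartesian extension belongs to $\mathcal B$. We show that $\mathcal B$ has finite rank.

If the divisor of $u\in E_0^*$ is in $\mathcal B$, then $gu/u$ is a unit on $U$. The groups $\Pic(X_0)$ and $\mathcal O(U)^*/K^*$ are finitely generated. It is thus enough to bound the rank of
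$$
\mathcal U=\{u\in E_0^*\mid gu/u\in K^*\}/K^*\,.
$$
Representatives of distinct elements of $\mathcal U$ are linearly independent over $K$. Otherwise, a shortest relation could be written $1+\sum a_iu_i=0$ with $a_i\in K^*$. Applying $g$ and subtracting, we would get $g(a_iu_i)=a_iu_i$, hence $u_i\in K^*$ by Lemma \ref{lem:basic}, a contradiction. Multiplicatively independent elements of $\mathcal U$ are therefore algebraically independent, and $\mathcal U$ has rank at most $d$.

It follows that $M_0|E_0$ is unramified over a dense open subset of $X_0$. Since $M_0\cap\bK=K$, the group $\Gal(M_0|E_0)$ is a quotient of the geometric fundamental group of this open set. So it is topologically finitely generated.

\smallskip
\emph{Step 3: conclusion.} The compositum $N_n$ of the subextensions of $M_0|E_0$ of degree at most $n$ is finite and Galois over $E_0$. It is a $\psi$-field, because $[E_0\cdot\psi N:E_0]\leq[N:E_0]$ for every subextension $N$. Replace $E$ by $EE_0$, which is projective by Lemma \ref{lem:closure}, and set $M=EM_0$. Properties (a) and (c) hold. Moreover, $M|E$ is ramified along finitely many prime divisors of a good model of $E$.

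Now replace $E$ by $EN_n$ for a large $n$, and the model by its normalization $X$ in this field. Then the inertia group of $M|E$ along each prime divisor of $X$ is trivial or infinite. Let $D$ be the sum of the prime divisors with infinite inertia. Property (b) follows from purity. Since $\psi M\subset M$ and $E$ is finite over $\psi E$, a prime divisor that $r$ maps into $D$ has infinite inertia. Thus $r^{-1}(D)\subset D$. As $r^{-1}(D)$ has at least as many components as $D$, equality holds.
\end{proof}

For the rest of this section, $E$, $M$, and $(X,D)$ are as in Proposition \ref{prop:tower}.

\subsection{The Shafarevich field}

The \emph{monodromy group} of an irreducible subvariety $Z\subset\bY$ is the image in $\Gal(M|E)$ of the fundamental group of the normalization of $Z$. We use Koll\'ar's Shafarevich map, which exists for normal varieties that need not be proper \cite[Theorem 4.1]{Ko93}. It is a dominant rational map ${\rm sh}$ on $\bY$ with the following property: there are countably many proper closed subsets $T_j\subset\bY$ such that a subvariety contained in no $T_j$ is contracted by ${\rm sh}$ if and only if its monodromy group is finite.

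Let $S\subset L$ be the algebraic closure of the function field of the target of ${\rm sh}$. We call it the \emph{Shafarevich field} of $M|E$.

\begin{lemma}\label{lem:shaf}
The field $S$ is stable under $G$, and $S\neq\bK$.
\end{lemma}

\begin{proof}
Let $S'$ be an algebraically closed field between $\bK$ and $L$. The Zariski closure over $S'$ of the generic point of $\bY$ is the geometric generic member of a family of subvarieties that covers a dense subset of $\bY$. A very general member of this family has monodromy group $\Gal(MS'|ES')$. It is contracted by ${\rm sh}$ exactly when $S\subset S'$. Hence
\begin{equation}\label{eq:shaf}
[MS':ES']<\infty\quad\Longleftrightarrow\quad S\subset S'\,.
\end{equation}
By (a), the extension $M\bK|E\bK$ is infinite, so $S\neq\bK$.

Let $k$ be as in (c). Then $kM\cdot S$ lies in a finite extension of $ES$, so it is finite over $kE\cdot S$. Applying $k^{-1}$ and using \eqref{eq:shaf}, we get $S\subset k^{-1}S$. These two algebraically closed fields have the same finite transcendence degree, so they are equal. Such elements $k$ generate $G$.
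\end{proof}

\subsection{Absence of ramification}

It is classical that a surjective endomorphism of a projective manifold that is not uniruled is \'etale. The following statement is an analogue for the tower $M$. We use the theorem of Miyaoka and Mori in the form \cite[Theorem II.5.8]{Ko96}: let $X'$ be a projective variety of dimension $d$, smooth along a curve $\gamma'$ with $K_{X'}\cdot\gamma'<0$, and let $H'$ be a nef divisor. Then every point of $\gamma'$ lies on a rational curve of $H'$-degree at most $2d\,(H'\cdot\gamma')/(-K_{X'}\cdot\gamma')$.

\begin{prop}\label{prop:etale}
If $S=L$, then $r$ is unramified along every prime divisor that is not contained in $D$.
\end{prop}

\begin{proof}
We work over $\bK$. Let $\Delta$ be the part of the ramification divisor of $r$ outside $D$, and suppose that $\Delta\neq0$. Since $r^{-1}(D)=D$, the ramification formula gives
$$
K_X+D\sim (r^n)^*(K_X+D)+\sum_{i=0}^{n-1}(r^i)^*\Delta\,.
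$$
Let $H$ be very ample. Each term of the sum has $H$-degree at least one. We can thus fix $n$ with $(r^n)^*(K_X+D)\cdot H^{d-1}<0$. Let $\gamma$ be the image under $r^n$ of a general complete intersection of $d-1$ members of $|H|$. These curves pass through a general point of $\bX$, and a general one avoids any given subset of codimension two. They satisfy $(K_X+D)\cdot\gamma<0$, and the number
$$
c=2d\,\frac{H\cdot\gamma}{-(K_X+D)\cdot\gamma}
$$
does not depend on the general choice made.

Write $M=\bigcup M_j$ as in (a), and let $\pi_j\colon X_j\to\bX$ be the normalization in $M_j\bK$. By (b), we have $K_{X_j}+D_j=\pi_j^*(K_X+D)$, where $D_j$ is the reduced preimage of $D$. For general $\gamma$, a component $\gamma'$ of $\pi_j^{-1}(\gamma)$ lies in the smooth locus of $X_j$ and is not contained in $D_j$. Hence $-K_{X_j}\cdot\gamma'\geq-\pi_j^*(K_X+D)\cdot\gamma'>0$. By the theorem of Miyaoka and Mori, the irreducible curves of $\pi_j^*H$-degree at most $c$ cover a dense subset of $X_j$.

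We may assume that the sets $T_j$ increase. Let $\mathcal Z_j$ be the set of irreducible curves $Z\subset\bX$ that meet $\bY\smallsetminus T_j$ and are the image of an irreducible curve of degree at most $c$ in $X_j$. The $\mathcal Z_j$ form a decreasing sequence of nonempty constructible subsets of the Chow variety of curves of degree at most $c$. Since $\bK$ is uncountable, some curve $Z$ belongs to all of them.

A component of $\pi_j^{-1}(Z)$ has degree at most $c$ over $Z$. So the monodromy group of $Z\cap\bY$ has image of order at most $c$ in every $\Gal(M_j|E)$, and it is finite. Therefore ${\rm sh}$ contracts $Z$. But $S=L$ means that ${\rm sh}$ is generically finite, and we may then assume that $T_1$ contains every curve that it contracts. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We shall prove the following statement.

\begin{thm}\label{thm:fields}
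The only projective field contained in $\cS$ is $K$.
\end{thm}

Theorem \ref{thm:main} follows at once. Indeed, apply Lemma \ref{lem:closure}(2) with $E=K(f)$ and $S=\cS$. The field $N$ that it provides is equal to $K$ by Theorem \ref{thm:fields}.

We first exclude maps to tori and to abelian varieties, and next the case where $r$ is invertible. From these two cases we deduce that the fundamental group of an invariant pair has no infinite linear image. The general case then follows from Section \ref{sec:aux} and the appendix.

\subsection{Tori and abelian varieties}

\begin{prop}\label{prop:b1}
Let $(X,D)$ be an invariant pair for a projective field $E\subset\cS$. Then every connected finite \'etale cover of $\bY$ has first Betti number zero. In particular, a smooth projective model of $E$ has irregularity zero.
\end{prop}

\begin{proof}
Suppose not. Then the cover $Y_n\to\bY$ with function field $E_n$ has positive first Betti number for some $n$.

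\smallskip
\emph{Step 1: a group of points.} We construct a complex algebraic group $A$, equal to $\Gm$ or to an abelian variety, and a group $\Lambda$ with
$$
A(\bK)\subset\Lambda\subset A(E_n)\,,
$$
such that $\Lambda$ is stable under $\psi$ and $\Gal(E_n|E)$, and $\Lambda/A(\bK)$ is finitely generated of positive rank.

Let $A'$ be the Albanese variety of a smooth compactification of $Y_n$. If $A'=0$, then $b_1(Y_n)$ is the rank of $\mathcal O(Y_n)^*/\bK^*$. We take $A=\Gm$ and $\Lambda=\mathcal O(Y_n)^*$. This group is stable under $\psi$, because the image of a unit is a unit outside a set of codimension two.

If $A'\neq0$, then \eqref{eq:En} yields an isogeny $A'\to A'^\psi$. Choose a finite extension $K_1$ of $\C(x)$ over which $A'$ is defined and semistable. Let $h(A')$ be the degree of the Hodge bundle divided by $[K_1:\C(x)]$. This number does not depend on $K_1$, it is invariant under isogeny in characteristic zero, and it vanishes only if $A'$ is isotrivial \cite[Chapter XI]{MB85}. Since $h(A'^\psi)=\chi(\psi)h(A')$, we get $h(A')=0$. So $A'\simeq A_{\bK}$ for a complex abelian variety $A$. We take $\Lambda=A(E_n)$. Its quotient by $A(\bK)$ is ${\rm Hom}(A',A_{\bK})$.

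\smallskip
\emph{Step 2: the logarithmic derivatives are algebraic.} Let $\mathfrak a$ be the Lie algebra of $A$, and let $\dlog\colon A(F)\to\mathfrak a\otimes_\C F$ be the logarithmic derivative with respect to $\theta$. It is a homomorphism with kernel $A(\C)$, and $\dlog\circ\,\psi=\chi(\psi)\,\psi\circ\dlog$.

Let $\mathcal W\subset\Omega_{E_n/\C}$ be the $\bK$-span of $dx$ and of the forms $y^*\omega$, where $y\in\Lambda$ and $\omega$ is an invariant $1$-form on $A$. It has finite dimension, and it is stable under $\psi$ and $\Gal(E_n|E)$. Set
$$
I_m=(\Sym^m_{\bK}\mathcal W)^{\Gal(E_n|E)}\,.
$$
By Galois descent, $I_m$ is a $K$-form of the space of invariants of the finite group $\Gal(E_n|E\bK)$. It is stable under $\psi$, because $\psi E\subset E$.

Contraction with $\theta$ is a $\bK$-linear map $\iota\colon\mathcal W\to\cS$. Extend it to a homomorphism of algebras $\Sym\mathcal W\to\cS$. In degree $m$, it commutes with $\psi$ up to the factor $\chi(\psi)^m$. By Proposition \ref{prop:linear}(1), $\iota(I_m)\subset K$. Every element of $\mathcal W$ is integral over $\bigoplus_m\bK I_m$, so $\iota(\mathcal W)\subset\bK$. In other words, $\dlog\Lambda\subset\mathfrak a\otimes\bK$.

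\smallskip
\emph{Step 3: descent to $K$.} For $k=K$ or $k=\bK$, consider the $\Q$-vector space
$$
Q(k)=(\mathfrak a\otimes_\C k)/\Q\dlog A(k)\,.
$$
Averaging over Galois orbits shows that $Q(K)=Q(\bK)^{\Gal(\bK|K)}$. Let $V\subset Q(\bK)$ be the $\Q$-span of the image of $\dlog\Lambda$. It is isomorphic to $(\Lambda/A(\bK))\otimes\Q$. So it is nonzero and finite-dimensional, and $\psi V=V$. The subgroup of $\Gal(\bK|K)$ that fixes $V$ pointwise is open and normalized by $\psi$. Its fixed field is $K$ by Lemma \ref{lem:basic}(3). Hence $V\subset Q(K)$.

\smallskip
\emph{Step 4: poles.} Put $x=e^t$, so that elements of $K$ become meromorphic functions of $t\in\C$, and $\theta=d/dt$. If $A$ is abelian, then $\dlog A(K)=0$, and an element of $Q(K)$ has a well-defined polar part at each point. If $A=\Gm$, the polar part is well defined modulo simple poles with rational residue. By Lemma \ref{lem:basic}(2), the set of points where some element of $V$ has a nonzero polar part is empty.

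Every element of $V$ is therefore represented by a Laurent polynomial in some $x^{1/j}$, and the nonconstant terms of this polynomial are uniquely determined. The exponents of these terms, for all elements of $V$, form a finite set that is stable under multiplication by $\chi(\psi)$. So there are none.

Thus, for $y\in\Lambda$, there are $m\geq1$ and $y_0\in A(\bK)$ such that $z=my-y_0$ has constant logarithmic derivative (we write $A$ additively). If $A=\Gm$, then $z$ is a monomial. If $A$ is abelian, then $z$ extends to the valuation ring of $F$. Then $\dlog z$ has positive valuation, so it vanishes. In both cases $z\in A(\bK)$. Hence $\Lambda/A(\bK)$ is a torsion group, a contradiction.
\end{proof}

\subsection{Invertible systems}

\begin{prop}\label{prop:invertible}
Let $E\subset\cS$ be a projective field with $\psi E=E$. Then $E=K$.
\end{prop}

\begin{proof}
Suppose that $E\neq K$. Then $E$ is transcendental over $K$, by Lemma \ref{lem:basic}. Replacing $E$ by $E\cdot\s E\cdots\s^mE$ for a large $m$, we may assume that its algebraic closure is stable under $\s$. Let $X$ be any good model. Then $r$ is an automorphism. By Proposition \ref{prop:b1}, the group $\Pic(\bX)$ is finitely generated, so $\Pic(X_F)=\Pic(\bX)$. The automorphisms of $\bX$ acting trivially on it form a linear algebraic group, whose identity component is $\mathcal A=\Aut^0(\bX)$.

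\smallskip
\emph{Step 1: $\mathcal A$ has a dense orbit.} We use a field of moduli, in the manner of the descent arguments of \cite{CH08}. Let $f\in X(F)$ be the point given by $E\subset F$. Let $\Sigma$ be the group of those $\tau\in\Aut(F|\C)$ for which $X_F$ has a $\tau$-semilinear automorphism that fixes $f$ and acts trivially on $\Pic(X_F)$.

Choose finitely many very ample line bundles that generate $\Pic(X_F)$. Their complete linear systems embed $X_F$ in a product $P$ of projective spaces. Let $O$ be the orbit of $(X_F,f)\in{\rm Hilb}(P)\times P$ under the product of the projective linear groups. Then $\tau\in\Sigma$ if and only if $\tau$ preserves $O$. So $\Sigma=\Aut(F|k)$, where $k$ is the smallest field of definition of $O$ containing $\C$. This field is finitely generated over $\C$.

Now $r$ and $\psi$ define a $\psi$-semilinear automorphism of $X_F$ that fixes $f$. Conjugating by it, we see that $\psi$ normalizes $\Sigma$. Hence $\psi k=k$, and $k=\C$ by Lemma \ref{lem:basic}(1). In particular, every $\tau\in\Aut(F|\bK)$ belongs to $\Sigma$. The natural action of such a $\tau$ on $X_F$ is trivial on $\Pic(X_F)$. So $\tau(f)$ is the image of $f$ under an $F$-automorphism of $X_F$ that is trivial on $\Pic(X_F)$. These points $\tau(f)$ are Zariski dense. Therefore $\mathcal A$ has a dense open orbit $\Omega\subset\bX$.

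\smallskip
\emph{Step 2: invariant divisors and finite extensions.} Let $B$ be an effective divisor on $X$ with $r^*B=B$. By Proposition \ref{prop:linear}(1),
\begin{equation}\label{eq:rigid}
H^0(X,\mathcal O_X(B))=K\,.
\end{equation}
A connected linear group moves a divisor within its linear equivalence class. So $B$ is $\mathcal A$-invariant and does not meet $\Omega$.

Let $D$ be the divisorial part of $\bX\smallsetminus\Omega$. It is defined over $K$, and $(X,D)$ is an invariant pair with $\pi_1(\bY)=\pi_1(\Omega)$. The fundamental group of a homogeneous space is finitely generated and virtually abelian. By Proposition \ref{prop:b1}, $\pi_1(\Omega)$ is finite.

Let $E'$ be a $\psi$-field that is finite over $E$. Then $\psi E'=E'$, so the branch divisor of $E'|E$ is invariant under $r$. Hence $E'|E$ is unramified over $\Omega$, and its degree is at most the order of $\pi_1(\Omega)$. There is thus a largest such field, and we replace $E$ by it. Since $E\cdot\s^{\pm1}E$ is a $\psi$-field finite over $E$, we now have $\s E=E$. All that precedes applies to every good model of this new field.

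\smallskip
\emph{Step 3: vector fields.} Choose the good model $X$ so that the Lie algebra
$$
\mathfrak g=H^0(X,T_{X/K})\subset\Der_K(E)
$$
of $\Aut^0(X)$ has minimal dimension. Transporting $X$ by $\s$ gives another good model of $E$, with Lie algebra $\s\mathfrak g\s^{-1}$. The normalized graph of the birational map between the two is a third good model. Its global vector fields descend to both. By minimality, $\s\mathfrak g\s^{-1}=\mathfrak g$.

By Proposition \ref{prop:linear}(2), we have $\mathfrak g=\mathfrak g_0\otimes_\C K$ for a $\C$-subspace $\mathfrak g_0$ stable under $\psi$. Let $\mathfrak h$ be the kernel of the map $\mathfrak g_0\otimes_\C E\to\Der_K(E)$. It is stable under $\psi$, so its smallest field of definition over $\C$ is mapped onto itself by $\psi$. By Lemma \ref{lem:basic}(1), $\mathfrak h$ is spanned by elements of $\mathfrak g_0$. Since $\mathfrak g_0\subset\Der_K(E)$, this forces $\mathfrak h=0$.

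The stabilizers of $\mathcal A$ on $\Omega$ are therefore finite, and $\Omega$ is affine. A nonconstant regular function on $\Omega$ has its poles along $D$. This contradicts \eqref{eq:rigid} for a multiple $B$ of $D$.
\end{proof}

\subsection{Linear representations of the fundamental group}

We need the following theorem of Cadorel, Deng, and Yamanoi \cite[Corollary B]{CDY}. In the projective case it goes back to Mok, Zuo, and Campana, Claudon, and Eyssidieux.

\begin{thm}[Cadorel, Deng, and Yamanoi]\label{thm:CDY}
Let $Y$ be a smooth complex quasi-projective variety. Assume that $\pi_1(Y)$ has a Zariski dense representation in a complex semisimple group of positive dimension. Then some proper birational modification of a finite \'etale cover of $Y$ has a dominant morphism to a positive-dimensional variety of log general type.
\end{thm}

A \emph{logarithmic tensor} of order $m$ on a smooth variety is a global section of $\Omega^1(\log B)^{\otimes m}$ on a smooth compactification with normal crossing boundary $B$. Such tensors pull back under morphisms and descend along finite \'etale Galois covers when they are invariant. Their space is unchanged by a proper birational modification, and by the removal of a closed set of codimension two.

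\begin{prop}\label{prop:norep}
Let $(X,D)$ be an invariant pair for a projective field $E\subset\cS$. Then every representation $\pi_1(\bY)\to\GL_n(\C)$ has finite image.
\end{prop}

\begin{proof}
Let $W$ be the finite-dimensional $K$-space of logarithmic tensors of order $m$ on $Y$. Since $r$ maps $Y'$ to $Y$, the space $W$ is stable under $\psi$. The kernel of the map
\begin{equation}\label{eq:eval}
W\otimes_KE\longrightarrow\Omega_{E/K}^{\otimes m}
\end{equation}
is also stable under $\psi$. As a point of a Grassmannian of $W$, it thus solves a projective system in which $R$ is an isomorphism. By Proposition \ref{prop:invertible}, this kernel is defined over $K$. It is therefore zero, and \eqref{eq:eval} is injective. It follows that if two nonzero logarithmic tensors on $\bY$ differ by a factor $u\in E\bK$, then $u\in\bK$.

The same holds on every finite \'etale Galois cover $Y_1$ of $\bY$. Indeed, let $\omega$ and $u\omega$ be nonzero logarithmic tensors on $Y_1$. Form the product
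$$
\prod_\tau\bigl(T\,\tau(\omega)-\tau(u\omega)\bigr)=\Bigl(\prod_\tau\tau(\omega)\Bigr)\prod_\tau\bigl(T-\tau(u)\bigr)
$$
in the symmetric algebra of $\Omega^{\otimes m}$, where $\tau$ runs over the Galois group. The coefficients of this polynomial in $T$ are logarithmic tensors on $\bY$. So the coefficients of $\prod_\tau(T-\tau(u))$ are in $\bK$, and $u\in\bK$.

A positive-dimensional variety of log general type has two logarithmic pluricanonical forms with a nonconstant ratio. Their pull-backs would contradict what we have just shown. So the conclusion of Theorem \ref{thm:CDY} fails for $\bY$ and for its finite \'etale covers. Consequently, every linear image of $\pi_1(\bY)$ is virtually solvable. An infinite, finitely generated, virtually solvable group has a subgroup of finite index that maps onto $\Z$. This is excluded by Proposition \ref{prop:b1}.
\end{proof}

\subsection{The general case}

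\begin{proof}[Proof of Theorem \ref{thm:fields}]
Suppose that $\cS$ contains a projective field $E\neq K$. For large $m$, the field $E\cdot\s E\cdots\s^mE$ is projective and its algebraic closure is stable under $G$. Among the projective fields $E\subset\cS$, different from $K$, whose algebraic closure $L$ is stable under $G$, choose one of minimal transcendence degree. This degree is positive by Lemma \ref{lem:basic}.

By Proposition \ref{prop:invertible}, we have $[E:\psi E]\geq2$. Every $\psi$-field finite over $E$ is projective and contained in $\cS$, so it has irregularity zero by Proposition \ref{prop:b1}. The assumptions of Section \ref{sec:aux} are thus satisfied. Let $M|E$ and $(X,D)$ be given by Proposition \ref{prop:tower}, and let $S\subset L$ be the Shafarevich field.

By Lemma \ref{lem:shaf}, $S$ is stable under $G$ and different from $\bK$. Let $N\subset S$ be the projective field given by Lemma \ref{lem:closure}(2). The field $S$ is algebraic over $EN$ and linearly disjoint from it over $N$. So $S$ is the algebraic closure of $N$. By minimality, $S=L$.

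Proposition \ref{prop:etale} now shows that $r$ is unramified in codimension one outside $D$. By Proposition \ref{prop:selfcover} below, $\pi_1(\bY)$ has a complex linear representation with infinite image. This contradicts Proposition \ref{prop:norep}.
\end{proof}

\appendix

\section{Fundamental groups of self-coverings}\label{app}

A \emph{contraction group} is a locally compact group with an automorphism $\alpha$ such that $\alpha^k(\gamma)\to1$ for every element $\gamma$. Gl\"ockner and Willis proved that a torsion-free, totally disconnected contraction group is a finite product of nilpotent $\ell$-adic Lie groups, for various primes $\ell$ \cite[Theorem B and Proposition 8.3]{GW10}. Reid \cite{Re14} applied contraction groups to endomorphisms of profinite groups, and van Limbeek \cite{vL} applied Reid's work to self-coverings. Step 1 below is Reid's decomposition. The point of the rest of the proof is to exclude torsion.

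\begin{prop}\label{prop:selfcover}
Let $(X,D)$ be an invariant pair. Assume that $r$ has degree $\delta\geq2$ and is unramified along every prime divisor not contained in $D$. Then $\pi_1(\bY)$ has a complex linear representation with infinite image.
\end{prop}

\begin{proof}
We work over $\bK$, with the notation of Section \ref{sec:pairs}. Let $\widetilde E=\bigcup_nE_n$. The group $\Gamma=\Gal(\widetilde E|E\bK)$ is the profinite completion of $\pi_1(\bY)$. Set $\Gamma_n=\Gal(\widetilde E|E_n)$.

By purity, $r^{-1}(\bY)\to\bY$ is finite \'etale. So $r^{-1}(\bY)$ is smooth, and it is an open subset of $\bY$ with complement of codimension at least two. Its universal profinite cover is therefore that of $\bY$, both through the inclusion and through $r$. This means that $\psi\widetilde E=\widetilde E$. Consequently
$$
\alpha(\gamma)=\psi^{-1}\gamma\psi
$$
defines an injective endomorphism of $\Gamma$ whose image has index $\delta$. By \eqref{eq:En}, $\alpha(\Gamma_n)\subset\Gamma_n$.

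\smallskip
\emph{Step 1: the contracting subgroup.} On each finite group $\Gamma/\Gamma_n$, the sequence $\alpha^{k!}$ is eventually constant and idempotent. In the limit we get an idempotent endomorphism of $\Gamma$. Let $C$ be its kernel and $\Gamma'$ its image. Then
$$
\Gamma=C\rtimes\Gamma',\qquad \alpha(\Gamma')=\Gamma',\qquad [C:\alpha(C)]=\delta\,,
$$
and for every $n$ we have $\alpha^k(C)\subset\Gamma_n$ when $k$ is large. In particular, $C$ is infinite.

\smallskip
\emph{Step 2: an invariant open set.} Let $X_n$ and $\widetilde X$ be the normalizations of $\bX\smallsetminus D$ in $E_n$ and in $\widetilde E$. Then $\psi$ induces a finite endomorphism $r_n$ of $X_n$ and an automorphism $\widetilde r$ of $\widetilde X$.

The inertia group in $\Gamma$ of a point of $\bX\smallsetminus D$ is the closure of the image of the local fundamental group of $\bY$ at that point. Up to conjugacy, it is constant along the finitely many strata of an algebraic Whitney stratification. Choose $n$ such that $\Gamma_n$ meets every finite inertia group trivially. The inertia groups of $\widetilde X\to X_n$ are then trivial or infinite.

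Let $U_n\subset X_n$ be the set of points with trivial inertia. It is the intersection of the open sets over which the maps $X_m\to X_n$ are \'etale. Each of these is the preimage of a union of strata, so $U_n$ is open. The automorphism $\widetilde r$ identifies the inertia group at a point $z$ with a subgroup of finite index of the inertia group at $r_n(z)$. Hence $r_n^{-1}(U_n)=U_n$.

Let $U_m\subset X_m$, for $m\geq n$, and $\widetilde U\subset\widetilde X$ be the preimages of $U_n$. Then $\widetilde U\to U_n$ is a profinite \'etale cover with group $\Gamma_n$. The map $r_m$ preserves $U_m$, and $\widetilde r$ is an automorphism of $\widetilde U$.

\smallskip
\emph{Step 3: $C$ is torsion-free.} Suppose that $C$ has a subgroup $P$ of prime order $\ell$. Replacing $P$ by $\alpha^k(P)$, we may assume that $P\subset\Gamma_n$. We use \'etale cohomology with coefficients in $\Z/\ell$.

The group $H^*(\widetilde U)$ is the union of the images $J_m$ of the finite groups $H^*(U_m)$. The automorphism $\widetilde r^{\,*}$ maps $J_m$ into itself, hence onto itself. So, for every $k$, each class in $J_m$ is pulled back by the composite
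$$
\widetilde U\xrightarrow{\ \widetilde r^{\,k}\ }\widetilde U\longrightarrow U_m\,.
$$
This composite is invariant under $P$ as soon as $\alpha^k(P)\subset\Gamma_m$. Therefore $H^*(\widetilde U/P)\to H^*(\widetilde U)$ is surjective.

It follows that $P$ acts trivially on $H^*(\widetilde U)$, and that the multiplicative Hochschild--Serre spectral sequence
$$
H^a(P)\otimes H^b(\widetilde U)\ \Longrightarrow\ H^{a+b}(\widetilde U/P)
$$
degenerates. So $H^a(P)$ injects into $H^a(\widetilde U/P)$ for every $a$. The first group is never zero. The second vanishes for $a>2\dim X$, because $\widetilde U/P$ is a limit of finite covers of $U_n$. This is a contradiction.

\smallskip
\emph{Step 4: the representation.} The increasing union $\bigcup_{k\geq0}\psi^kC\psi^{-k}$, with $C$ as an open subgroup, is a totally disconnected contraction group for $\alpha$. It is torsion-free by Step 3. By the theorem of Gl\"ockner and Willis, $C$ is nilpotent and is a finite product of topologically finitely generated pro-$\ell$ groups.

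Since $C$ is infinite, there is a prime $\ell$ for which its largest torsion-free abelian pro-$\ell$ quotient $V$ is isomorphic to $\Z_\ell^e$ with $e\geq1$. The group $\Gamma'$ acts on $V$, and we obtain a continuous homomorphism
$$
\Gamma=C\rtimes\Gamma'\longrightarrow V\rtimes\GL(V)\subset\GL_{e+1}(\Q_\ell)
$$
whose image contains $V$. The image of $\pi_1(\bY)$ is dense in it, hence infinite. It remains to embed $\Q_\ell$ in $\C$.
\end{proof}

\begin{thebibliography}{ADHW}

\bibitem[AB17]{AB17} B. Adamczewski and J. P. Bell, \emph{A problem about Mahler functions}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{17} (2017), 1301--1355.

\bibitem[ADHW]{ADHW} B. Adamczewski, T. Dreyfus, C. Hardouin, and M. Wibmer, \emph{Algebraic independence and linear difference equations}, arXiv:2010.09266. Numbering refers to the version of October 2020.

\bibitem[AF20]{AF20} B. Adamczewski and C. Faverjon, \emph{Mahler's method in several variables and finite automata}, arXiv:2012.08283.

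\bibitem[AF26]{AF26} B. Adamczewski and C. Faverjon, \emph{Linear disjointness and values of Mahler M-functions}, arXiv:2611.12396.

\bibitem[BRS10]{BRS} J. Bell, D. Rogalski, and S. J. Sierra, \emph{The Dixmier--Moeglin equivalence for twisted homogeneous coordinate rings}, Israel J. Math. \textbf{180} (2010).

\bibitem[CDY22]{CDY} B. Cadorel, Y. Deng, and K. Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties}, arXiv:2212.12225.

\bibitem[Can10]{Ca10} S. Cantat, \emph{Invariant hypersurfaces of endomorphisms}, 2010.

\bibitem[CH08]{CH08} Z. Chatzidakis and E. Hrushovski, \emph{Difference fields and descent in algebraic dynamics, I}, J. Inst. Math. Jussieu \textbf{7} (2008).

\bibitem[CH12]{CH12} Z. Chatzidakis and E. Hrushovski, \emph{An invariant for difference field extensions}, Ann. Fac. Sci. Toulouse Math. \textbf{21} (2012).

\bibitem[DS02]{DS02} T.-C. Dinh and N. Sibony, \emph{Sur les endomorphismes holomorphes permutables de $\mathbb P^k$}, Math. Ann. \textbf{324} (2002).

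\bibitem[GW10]{GW10} H. Gl\"ockner and G. A. Willis, \emph{Classification of the simple factors appearing in composition series of totally disconnected contraction groups}, J. Reine Angew. Math. \textbf{643} (2010); arXiv:math/0604062.

\bibitem[Kol93]{Ko93} J. Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. \textbf{113} (1993), 177--215.

\bibitem[Kol96]{Ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Mah29]{Ma29} K. Mahler, \emph{Arithmetische Eigenschaften der L\"osungen einer Klasse von Funktionalgleichungen}, Math. Ann. \textbf{101} (1929), 342--366.

\bibitem[MNS22]{MNS} A. Medvedev, K. D. Nguyen, and T. Scanlon, \emph{Skew-invariant curves and the algebraic independence of Mahler functions}, arXiv:2203.05083.

\bibitem[MB85]{MB85} L. Moret-Bailly, \emph{Pinceaux de vari\'et\'es ab\'eliennes}, Ast\'erisque \textbf{129} (1985).

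\bibitem[Nak10]{Na10} N. Nakayama, \emph{Intersection sheaves over normal schemes}, J. Math. Soc. Japan \textbf{62} (2010), 487--595.

\bibitem[Rei14]{Re14} C. D. Reid, \emph{Endomorphisms of profinite groups}, Groups Geom. Dyn. \textbf{8} (2014); arXiv:1112.3916.

\bibitem[SS19]{SS19} R. Sch\"afke and M. F. Singer, \emph{Consistent systems of linear differential and difference equations}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[vdP87]{vdP87} A. J. van der Poorten, \emph{Remarks on automata, functional equations and transcendence}, S\'eminaire de Th\'eorie des Nombres de Bordeaux (1986--1987), Exp. 27.

\bibitem[vL17]{vL} W. van Limbeek, \emph{Structure of normally and finitely non-co-Hopfian groups}, arXiv:1710.02179.

\bibitem[Wil04]{Wi04} G. A. Willis, \emph{Tidy subgroups for commuting automorphisms of totally disconnected groups: an analogue of simultaneous triangularisation of matrices}, New York J. Math. \textbf{10} (2004); arXiv:math/0302201.

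\bibitem[Zan98]{Za98} U. Zannier, \emph{On a functional equation relating a Laurent series $f(x)$ to $f(x^m)$}, Aequationes Math. \textbf{55} (1998).

\end{thebibliography}

\end{document}
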